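\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\ZT}{\mathbb Z_2}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\MI}{\mathcal I}
\newcommand{\MF}{\mathcal F}
\newcommand{\MJ}{\mathcal J}
\newcommand{\MN}{\mathcal N}
\newcommand{\MX}{\mathcal X}
\newcommand{\MV}{\mathcal V}
\newcommand{\bx}{\mathbf x}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Arbitrary branch sets for a given metric]{Nondegenerate $\ZT$ harmonic 1-forms with arbitrary branch set for a given metric}
\author{Claude}
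\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct nondegenerate $\ZT$ harmonic 1-forms with arbitrary branch sets without adapting the metric to the form. For every link $L$ there is a number $b(L)$ with the following property: if a closed 3-manifold has first Betti number at least $b(L)$, possibly with twisted coefficients, then an open dense set of its metrics carries such a form branched along $L$. This applies to infinitely many rational homology spheres. Every link also occurs for the Euclidean metric on $\R^3$, and for the hyperbolic metric on a finite cover of any closed hyperbolic 3-manifold. On a noncompact manifold, the necessary topological condition on a compact branch set is sufficient for every metric. We also treat higher dimensions.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Multivalued harmonic 1-forms}
Throughout, $(M,g)$ is a connected Riemannian manifold of dimension $n\geq3$ without boundary. Let $L\subset M$ be a nonempty compact cooriented smooth submanifold of codimension two. Let $\MI\to M\setminus L$ be a flat Euclidean line bundle with holonomy $-1$ around each meridian of $L$. A multivalued harmonic 1-form with \emph{branch set} $L$ is a closed and coclosed $\MI$ valued 1-form $v$ which is square integrable near $L$. It is a \emph{$\ZT$ harmonic 1-form} if it is nonzero and bounded near $L$.

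These forms arise as limits of divergent sequences of flat $SL(2,\mathbb C)$ connections \cite{Taubes}, and they generate branched deformations of special Lagrangian submanifolds \cite{HeSL}. In such problems the metric is usually given in advance. The goal of this paper is to find out which branch sets can occur for a given metric.

\subsection{Nondegeneracy and earlier constructions}
The normal bundle $N$ of $L$ is a complex line bundle, and $\MI$ determines a square root $N^{1/2}$. Let $z$ be the normal coordinate and $r=|z|$. Near $L$ we have $v=du$ for a harmonic section $u$ of $\MI$. By Donaldson's expansion \cite{Don},
\[
u=\re(Az^{1/2})+O(r^{3/2}),\qquad A\in\Gamma(N^{-1/2}).
\]
The form is bounded exactly when $A\equiv0$. In that case $u=\re(Bz^{3/2})+O(r^2)$, and we call $B\in\Gamma(N^{-3/2})$ the \emph{leading coefficient}.

\begin{definition}
A $\ZT$ harmonic 1-form is nondegenerate if its leading coefficient has no zeros.
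\end{definition}

The equation $A\equiv0$ imposes infinitely many conditions, and most constructions meet them by choosing the metric. He \cite{He} used generic $\mathbb Z_3$ invariant metrics and obtained infinitely many rational homology spheres with nondegenerate forms. Gluing and surgery constructions are given in \cite{HP,CHY}. Chen and He \cite{CH} found a metric with a nondegenerate form on every closed oriented 3-manifold. Closest to the present paper, Chen, He and Salm \cite{CHS} realized every closed $L\subset\R^n$ with trivial normal bundle as a branch set, after changing the Euclidean metric on a compact set.

Much less is known for a given metric. He, Wentworth and Zhang \cite{HWZ} obtained $\ZT$ harmonic 1-forms, with possibly nonsmooth branch set, for every metric on a reducible or Haken 3-manifold. On Euclidean space, Yan \cite{Yan1} found nondegenerate forms branched along ellipsoids; see \cite{LMZ,Zhou} for rigidity results and further quadric examples. He then glued them in at zeros of harmonic 1-forms on closed manifolds \cite{Yan2}. To our knowledge, no compact knotted branch set was known for a nondegenerate form on Euclidean $\R^3$.

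\subsection{Main results}
Our first theorem is a topological condition under which a generic metric, with no symmetry imposed, realizes a given branch set.

\begin{theorem}\label{thm:generic}
For every closed oriented submanifold $L\subset\R^n$ of codimension two, there is an integer $b(L)$ with the following property. Let $M$ be a closed $n$-manifold with a flat Euclidean line bundle $J$, possibly trivial, such that
\[
\dim H^1(M;J)\geq b(L).
\]
Then every metric in a $C^\infty$ open and dense set of metrics on $M$ carries a nondegenerate $\ZT$ harmonic 1-form whose branch set is the image of $L$ under an embedding $\R^n\to M$.
\end{theorem}

Some hypothesis on $M$ is needed, because positive Ricci curvature is an open condition which excludes $\ZT$ harmonic 1-forms. On a connected sum of $k$ copies of $\mathbb{RP}^3$, the bundle which is nontrivial on each summand has $\dim H^1(M;J)=k-1$. This gives the following.

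\begin{corollary}
For every link $L$ there are infinitely many rational homology 3-spheres on which an open dense set of metrics carries a nondegenerate $\ZT$ harmonic 1-form branched along a copy of $L$.
\end{corollary}

On noncompact manifolds, no genericity is needed. We say that $L'$ is \emph{$\ep$-close} to $L$ if it is the normal graph of a smooth section of $N$ with $C^1$ norm less than $\ep$. We then use the resulting isotopy to identify bundles and cohomology classes.

\begin{theorem}\label{thm:open}
Let $(M,g)$ be any noncompact Riemannian manifold, and let $(L,\MI)$ be as above. Let $B$ be a smooth nowhere vanishing section of $N^{-3/2}$, let $\mathfrak c\in H^1(M\setminus L;\MI)$, and let $\ep>0$. Then $(M,g)$ carries a nondegenerate $\ZT$ harmonic 1-form in the class $\mathfrak c$, with branch set $\ep$-close to $L$ and leading coefficient uniformly within $\ep$ of $B$.

In particular, $(L,\MI)$ is realized up to isotopy if and only if $N^{-3/2}$ is trivial. This condition always holds when $n=3$.
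\end{theorem}

For the Euclidean metric we can also control the growth.

\begin{theorem}\label{thm:euclid}
Let $L\subset\R^n$ be a closed oriented submanifold of codimension two, and let $\ep>0$. There is a nondegenerate $\ZT$ harmonic 1-form $du$ on Euclidean $\R^n$ with branch set $\ep$-close to $L$, such that $u=h+O(|x|^{2-n})$ at infinity for a harmonic polynomial $h$. In particular, every link type occurs in Euclidean $\R^3$.
\end{theorem}

\begin{theorem}\label{thm:hyp}
Let $M$ be a closed hyperbolic 3-manifold, let $L\subset\HH^3$ be any link, and let $\ep>0$. Then the hyperbolic metric on some finite cover of $M$ carries a nondegenerate $\ZT$ harmonic 1-form whose branch set is the embedded image of a link $\ep$-close to $L$.

The same holds for closed oriented $L\subset\HH^n$ of codimension two, if $M$ is a closed arithmetic hyperbolic $n$-manifold which has a finite cover with $b_1>0$.
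\end{theorem}

Millson \cite{Mil} gave such arithmetic manifolds in every dimension. We note two limitations. Our proof gives no explicit value of $b(L)$, and on closed manifolds the branch sets we produce lie in balls.

The proofs have two steps. In Section 2 we show that a harmonic form which is close to a model near $L$ can be made nondegenerate by moving $L$. The required closeness depends only on a tube around $L$, however large the form is elsewhere. In Sections 3 and 4 we produce such forms by approximation.

That moving $L$ changes $A$ by a multiple of $B$ is the basis of Donaldson's deformation theorem \cite{Don}, which he proved with Nash--Moser theory. We use the same mechanism in a gauge where the contraction principle applies. Our linear estimate is of the type found in \cite{Don,DS}, and smoothness comes from Angenent's parameter trick \cite{Ang}. The approximation argument goes back to Lax and Malgrange \cite{Lax,Mal}, and its use to realize knots is due to Enciso and Peralta-Salas \cite{EP}. Shrinking a Euclidean model into a closed manifold follows \cite{Yan2}, and our transversality computation is modeled on \cite[Section 2.2]{He}.

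\section{Moving the branch set}
In this section we fix $L$, $\MI$, the metric near $L$, and a smooth nowhere vanishing section $B$ of $N^{-3/2}$. We write $\Delta=\dv\nabla$.

\subsection{Preliminaries}
Let $r$ be the distance to $L$, let $T_\rho=\{r\leq\rho\}$, and put $T=T_{r_0}$ for a small $r_0$. We identify $T$ with a disc bundle in $N$ by the normal exponential map. Coordinates $t$ on $L$ and a unitary frame of $N$ give charts $(t,z)$, $z=x_1+ix_2=re^{i\theta}$, in which
\begin{equation}\label{fermi}
g^{x_\alpha x_\beta}=\delta_{\alpha\beta}+O(r^2),\qquad g^{t_ix_\alpha}=O(r).
\end{equation}
Sections of $\MI$ have only half-integer Fourier modes in $\theta$. Hence
\begin{equation}\label{hardy}
\int_{T_\rho}r^{-2}|u|^2\leq C\int_{T_\rho}|\nabla u|^2\qquad(\rho\leq r_0).
\end{equation}
So a section of finite energy $\int|\nabla u|^2$ is a limit in energy of sections vanishing near $L$. We may therefore integrate by parts across $L$, and Rellich's lemma holds. Harmonic sections are understood to have finite energy near $L$.

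Suppose that $T$ lies in a connected manifold $M$, with $\MI$ defined on $M\setminus L$. Complete $C_c^\infty(M\setminus L;\MI)$ in the energy norm. By \eqref{hardy} and the Poincar\'e inequality for $|u|$, the completion embeds in $L^2_{\rm loc}$. For each compactly supported $L^2$ section $f$, it thus contains a unique $Gf$ with $\Delta Gf=f$. The operator $G$ is symmetric, and
\begin{equation}\label{green}
\|Gf\|_{L^2(T)}\leq C\|f\|_{L^2(T)}\quad\text{if }\operatorname{supp}f\subset T,
\end{equation}
with $C$ \emph{independent of $M$}.

\begin{lemma}\label{lem:model}
For every integer $m\geq2$ there is a smooth section $u_0=\re(Bz^{3/2})+R$ of $\MI$ over $T\setminus L$ such that
\[
R=O(r^{9/4}),\qquad f_0:=\Delta u_0=O(r^m).
\]
These bounds persist under any number of derivatives $r\pa_r,\pa_\theta,\pa_t$.
\end{lemma}
\begin{proof}
By \eqref{fermi}, $r^2\Delta=(r\pa_r)^2+\pa_\theta^2+rD$, where $D$ is a differential operator in $r\pa_r,\pa_\theta,\pa_t$ with coefficients smooth in $(r,\theta,t)$. Fix $\mu>0$, and consider finite sums $r^\mu\sum_j(\log r)^j\phi_j$, with $\phi_j$ smooth sections of $\MI$ over the circle bundle. The operator $(r\pa_r)^2+\pa_\theta^2$ maps this space onto itself. Indeed, on Fourier modes other than $\pm\mu$ it is invertible plus nilpotent. On the modes $\pm\mu$ it acts on polynomials in $\log r$ by $p\mapsto p''+2\mu p'$. Starting from $\re(Bz^{3/2})$, we can therefore remove the terms of order $\mu=\frac52,\frac72,\dots$ from $r^2\Delta u_0$ one after another.
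\end{proof}

Let $C^k_\mu$ be the following weighted space on $T\setminus L$. For each point $y$, take the $C^{k,1/2}$ norm on the ball of radius $r(y)/2$ about $y$, rescaled to unit size. Multiply it by $r(y)^{-\mu}$ and take the supremum over $y$. On $L$ we write $C^{3/2}$ for $C^{1,1/2}$.

We extend a section $s$ of a Hermitian or Euclidean bundle over $L$ to $T$ by averaging at scale $r$:
\[
Es(p,z)=\int_{T_pL}k(\xi)\,s(\exp_p r\xi)\,d\xi .
\]
Here $k$ is a radial bump function of integral one, and values are compared by parallel transport. In a chart, $Es=\int\tilde k(t,r,\xi)s(t+r\xi)\,d\xi$ with a smooth kernel, and $Es-s=O(r^2)$ for smooth $s$. Subtracting a Taylor polynomial and differentiating the kernel gives
\begin{equation}\label{ext}
\begin{aligned}
s\in C^{1/2}:&\quad |Es-s|\lesssim r^{1/2},\quad |\pa^jEs|\lesssim r^{1/2-j}\quad(j\geq1),\\
s\in C^{3/2}:&\quad |\pa^j(Es-s)|\lesssim r^{3/2-j}\ (j=0,1),\quad |\pa^jEs|\lesssim r^{3/2-j}\ (j\geq2).
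\end{aligned}
\end{equation}
The implied constants are proportional to the norm of $s$. If the metric on $L$ and the connection depend smoothly on parameters, so does the kernel. Hence $E$ does too, in the operator norms given by \eqref{ext}.

\subsection{The nonlinear equation}
Let $\delta>0$ be small. Let $\chi$ be a fixed function of $r/\delta$ which equals $1$ on $T_{\delta/8}$ and is supported in the interior of $T_{\delta/4}$. Below, $K$ denotes a sufficiently large integer depending only on $n$, and not on $m$. All statements are for sufficiently small $\delta$, so constants independent of $\delta$ can be absorbed in $\delta^{-K}$.

Let $\MX$ be the Banach space of triples $\bx=(\sigma,b,\omega)$ with
\[
\sigma\in C^{3/2}(L;N),\quad b\in C^{1/2}(L;N^{-3/2}),\quad \omega\in C^2_2,\quad\omega|_{\pa T}=0.
\]
For small $\sigma$, let $L_\sigma\subset T$ be its graph. The fibre $N_p$ is identified with $T_{\sigma(p)}M/T_{\sigma(p)}L_\sigma$, and so inherits a quotient metric. Let $\Lambda_\sigma(p)$ be the positive symmetric endomorphism of $N_p$ which is an isometry from the original metric to this quotient metric. It is a smooth function of the 1-jet of $\sigma$. By \eqref{fermi}, $\Lambda_\sigma-1$ vanishes to second order at the zero jet.

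Define a fibre-preserving map, a vertical vector field and a section of $\MI$ by
\[
\Phi_\sigma(z)=z+\chi\big(E\sigma+E(\Lambda_\sigma-1)z\big),\qquad X_\sigma=\chi E\sigma,\qquad Y_b=\chi\re(Eb\,z^{3/2}).
\]
If $\|\sigma\|\leq\delta^K$, then $\Phi_\sigma$ is a $C^{3/2}$ diffeomorphism of $T$ taking $L$ to $L_\sigma$. It is smooth off $L$ and is the identity outside $T_{\delta/4}$. We set
\[
\MF(\bx)=\Delta_{\Phi_\sigma^*g}(u_0+Y_b+\omega),\qquad \MJ\bx=-X_\sigma u_0+Y_b+\omega .
\]

\begin{lemma}\label{lem:nonlinear}
The map $\MF$ is smooth from the ball $\|\bx\|<\delta^K$ to $C^0_0$. The linear map $\Delta\MJ:\MX\to C^0_0$ has norm at most $\delta^{-K}$, and
\[
\MF(\bx)=f_0+\Delta\MJ\bx+\MN(\bx),\qquad \MN(0)=0,\qquad \|D\MN(\bx)\|\leq\delta^{-K}(\|\bx\|+\delta^m).
\]
The section $\MN(\bx)$ is supported in $T_{\delta/4}$ and depends only on $\sigma$, $b$ and $\omega|_{T_{\delta/4}}$.
\end{lemma}
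\begin{proof}
In a chart, let $\mathcal A$ be the Banach algebra of bounded functions $\phi$ with $\pa\phi\in C^0_{-1/2}$. Composition with a smooth function is a smooth operation on $\mathcal A$. Elements of $\mathcal A$ extend continuously to $L$, and those which vanish on $L$ lie in $C^0_{1/2}$.

By \eqref{ext}, the components of $\Phi_\sigma$ and $D\Phi_\sigma$ lie in $\mathcal A$ and depend smoothly on $\sigma$. The same then holds for $g_\sigma=\Phi_\sigma^*g$ and its inverse. Along $L$, the vertical derivative of $\Phi_\sigma$ is $\Lambda_\sigma$. So the quotient metric of $g_\sigma$ on $N$ is the original one, which means that $g_\sigma^{x_\alpha x_\beta}=\delta_{\alpha\beta}$ on $L$. Schematically, therefore,
\[
\Delta_{g_\sigma}=\Delta_x+C^0_{1/2}\,\pa_x\pa_x+C^0_0\,\pa_t\pa+C^0_{-1/2}\,\pa,
\]
where $\Delta_x$ is the flat Laplacian of the fibre. The coefficients depend smoothly on $\sigma$ in the indicated spaces. On the other hand, Lemma \ref{lem:model} and \eqref{ext} show that $u=u_0+Y_b+\omega$ satisfies
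\[
\Delta_xu\in C^0_0,\qquad \pa_x\pa_xu\in C^0_{-1/2},\qquad \pa_t\pa u\in C^0_0,\qquad \pa u\in C^0_{1/2}.
\]
This proves that $\MF$ is smooth. The parameter $\delta$ enters only through multiplication by $\chi$, which costs at most $C\delta^{-2}$ each time. So the first two derivatives of $\MF$ are bounded by a fixed power of $\delta^{-1}$.

The derivative of $\sigma\mapsto\Phi_\sigma$ at $0$ is $X_\sigma$. Differentiating $\Delta_{\Phi^*g}=\Phi^*\Delta(\Phi^{-1})^*$ at points off $L$ gives
\[
D\MF(0)\bx=\Delta\MJ\bx+X_\sigma f_0 .
\]
The last term has norm at most $C\delta^{m-1}\|\sigma\|$, and the estimates follow. Outside $T_{\delta/4}$ we have $\MF(\bx)=f_0+\Delta\omega$, so $\MN$ vanishes there.
\end{proof}

\subsection{The linear estimate}
Fix a cutoff $\zeta$ which equals $1$ on $T_{r_0/2}$ and vanishes near $\pa T$.

\begin{lemma}\label{lem:linear}
Let $w$ be a section of finite energy on $T$ with $f=\Delta w\in C^0_0$. There are unique $\sigma\in C^{3/2}$ and $b\in C^{1/2}$ such that $\omega=w+X_\sigma u_0-Y_b$ is $O(r^2)$, and
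\[
\|(\sigma,b,\zeta\omega)\|_{\MX}\leq\delta^{-K}\big(\|f\|_{C^0_0}+\|w\|_{L^2(T)}\big).
\]
Moreover, $\Delta\MJ:\MX\to C^0_0$ is an isomorphism whose inverse has norm at most $\delta^{-K}$.
\end{lemma}
\begin{proof}
\emph{Step 1: the flat case.} Consider a homogeneous harmonic section on $\R^{n-2}\times\mathbb C$. Its Fourier coefficient of order $\nu\in\{\frac12,\frac32,\dots\}$ is $r^\nu q(t,r)$, where
\[
q_{rr}+\frac{2\nu+1}{r}q_r+\Delta_tq=0.
\]
Regard $q$ as a function on $\R^{n-2}\times\R^{2\nu+2}$. By \eqref{hardy} it has locally finite energy, and it is harmonic off a subspace of codimension at least three. So it is harmonic everywhere, and is a polynomial in $t$ and $r^2$. Thus the degrees of homogeneity are $\frac12,\frac32,\frac52,\dots$. The solutions of degree at most $\frac32$ span the space $\mathcal Q$ of sections
\[
\re\big(a(t)z^{1/2}+cz^{3/2}\big),\qquad a\text{ affine},\ c\in\mathbb C.
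\]
Write $\|\cdot\|_\rho$ for the root mean square on the ball of radius $\rho$. Expanding in eigensections on the sphere, we find for every harmonic section $h$ on the unit ball a $Q\in\mathcal Q$ with
\begin{equation}\label{flat}
\|Q\|_1\leq\|h\|_1,\qquad\|h-Q\|_\tau\leq\tau^{5/2}\|h\|_1\quad(\tau\leq1).
\end{equation}

\emph{Step 2: the curved models.} In a fixed chart, let $\mathcal P$ be the space of sections
\[
P=-s(t)\cdot\pa_xu_0+\re(cz^{3/2}),\qquad s\text{ affine},\ c\in\mathbb C,
\]
and let $|P|$ be the norm of the coefficients $(s,c)$. The only unbounded second derivatives of $u_0$ are $\pa_x\pa_xu_0=O(r^{-1/2})$. By \eqref{fermi}, they enter $[\Delta,s\cdot\pa_x]u_0$ with coefficients $O(r)$. It follows that $|\Delta P|\leq C|P|$.

Now centre the balls at $p\in L$, and set $P^0=\re(-\frac32B(p)s(t)z^{1/2}+cz^{3/2})$. Since $B(p)\neq0$, the map $P\mapsto P^0$ is an isomorphism onto $\mathcal Q$. Lemma \ref{lem:model} gives $\|P-P^0\|_\rho\leq C\rho^{3/4}\|P^0\|_\rho$. For small $\rho$ we therefore have
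\begin{equation}\label{equiv}
\|P\|_\rho\asymp|s(p)|\rho^{1/2}+(|ds|+|c|)\rho^{3/2}.
\end{equation}

We claim that there are $\tau\in(0,\frac12)$ and $C$ such that, for all small $\rho$ and every finite energy section $w'$, some $P\in\mathcal P$ satisfies
\begin{equation}\label{step}
\|w'-P\|_{\tau\rho}\leq\tfrac12\tau^2\|w'\|_\rho+C\rho^2\sup|\Delta w'|,\qquad\|P\|_\rho\leq C\|w'\|_\rho .
\end{equation}
Normalize $\|w'\|_\rho=1$. If $\rho$ and $\rho^2\sup|\Delta w'|$ are small, the Caccioppoli inequality and Rellich's lemma show that the rescaled $w'$ is as close as we like, in $L^2$ of the half ball, to a flat harmonic section of bounded norm. Then \eqref{step} follows from \eqref{flat}, with $\tau$ chosen first. If $\rho^2\sup|\Delta w'|$ is not small, take $P=0$ and $C$ large.

\emph{Step 3: iteration.} Put $\rho_j=\tau^j\rho_0$ and $P_0=0$. Applying \eqref{step} to $w-P_j$ gives $P_{j+1}$. By \eqref{equiv}, the numbers $e_j=\rho_j^{-2}\|w-P_j\|_{\rho_j}$ satisfy
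\[
e_{j+1}\leq\tfrac12e_j+C(\sup|f|+|P_j|),\qquad|P_{j+1}-P_j|\leq C\rho_j^{1/2}e_j .
\]
Fix $\rho_0$ small, and let $S=\|f\|_{C^0_0}+\|w\|_{L^2(T)}$. Induction gives $e_j\leq CS$. Summing the increments by means of \eqref{equiv}, we get a limit $P_p$, with coefficients $(s_p,c_p)$, such that
\[
|P_p|\leq CS,\qquad\|w-P_p\|_\rho\leq CS\rho^2\quad(\rho\leq\rho_0).
\]
If $p'\in L$ is at distance $\rho$ from $p$, then \eqref{equiv} for $P_p-P_{p'}$, centred at $p'$, gives
\[
|s_p(p')-s_{p'}(p')|\leq CS\rho^{3/2},\qquad|ds_p-ds_{p'}|+|c_p-c_{p'}|\leq CS\rho^{1/2}.
\]
Hence $\sigma(p)=s_p(p)$ is $C^{3/2}$ with first Taylor polynomial $s_p$, and $b(p)=c_p$ is $C^{1/2}$. Their norms are at most $CS$. They are the only sections for which
\[
w+\sigma\cdot\pa_xu_0-\re(bz^{3/2})
\]
is of order $r^2$ in the mean, so they do not depend on the chart.

Consider a ball of radius $r/2$ centred at distance $r$ over $p$, on which $\chi=1$. There
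\[
\omega=(w-P_p)+(E\sigma-s_p)\cdot\pa_xu_0-\re\big((Eb-c_p)z^{3/2}\big)
\]
has root mean square at most $CSr^2$, by \eqref{ext}. Also $\Delta\omega=f-\Delta\MJ(\sigma,b,0)$ is bounded in $C^0_0$ by Lemma \ref{lem:nonlinear}. Interior Schauder estimates give the bound on $\zeta\omega$. The region $r\geq\delta/16$ costs only a fixed power of $\delta^{-1}$.

Finally, $\Delta\MJ$ is onto with the stated bound: solve the Dirichlet problem on $T$ and add the Schauder estimate at $\pa T$. If $\Delta\MJ\bx=0$, then $\MJ\bx$ is harmonic, has finite energy and vanishes on $\pa T$. So it is zero, and uniqueness gives $\bx=0$.
\end{proof}

\subsection{Correcting an approximate solution}
From now on $m=10K$.

\begin{proposition}\label{prop:correct}
Given $\ep>0$, every sufficiently small $\delta$ has the following property. Let $M$ be any connected Riemannian manifold containing $T$, with $\MI$ defined on $M\setminus L$. Let $V$ be a closed and coclosed $\MI$ valued 1-form on $M\setminus L$, with $V=dU$ on $T\setminus L$ and
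\begin{equation}\label{close}
\|U-u_0\|_{L^2(T_\delta)}\leq\delta^m .
\end{equation}
Then $M$ carries a nondegenerate $\ZT$ harmonic 1-form $v$ in the class of $V$, with branch set $\ep$-close to $L$ and leading coefficient within $\ep$ of $B$. Outside $T$ we have $v=V+dGf$ for a bounded $f$ supported in $T$.

One $\delta$ works for all members of a smoothly convergent sequence of metrics on $T$ which have the same normal coordinates, each taken with its own $u_0$.
\end{proposition}
\begin{proof}
\emph{Existence.} Let $\chi'$ be a cutoff at scale $\delta$ which equals $1$ on $T_{\delta/4}$ and is supported in $T_{\delta/2}$. Put $\bar V=V-d(\chi'(U-u_0))$. Then $\bar V=du_0$ on $T_{\delta/4}$, and
\[
\bar f:=\dv\bar V=\chi'f_0-[\Delta,\chi'](U-u_0)
\]
is supported in $T_\delta$. Interior estimates and \eqref{close} give $\|\bar f\|_{C^0_0}\leq\delta^{9K}$.

Let $f\in C^0_0$ be supported in $T_\delta$. Apply Lemma \ref{lem:linear} to $w=Gf$, and write $\bx(f)=(\sigma,b,\zeta\omega)$. By \eqref{green}, we have $\|\bx(f)\|\leq\delta^{-K}\|f\|$, independently of $M$. Extend $\omega$ to $M\setminus L$ by $\omega=Gf$ outside $T_{\delta/4}$, and extend $\Phi_\sigma$ by the identity. The closed form $\tilde v=\bar V+d(Y_b+\omega)$ satisfies
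\[
\dv_{\Phi_\sigma^*g}\tilde v=\bar f+f+\MN(\bx(f)).
\]
On the ball $\|f\|\leq2\delta^{9K}$, the map $f\mapsto\MN(\bx(f))$ has Lipschitz constant at most $3\delta^{6K}$. So $f\mapsto-\bar f-\MN(\bx(f))$ is a contraction of this ball. Let $f$ be its fixed point and $\bx=\bx(f)$. Then $\|\bx\|\leq2\delta^{8K}$, and $v=(\Phi_\sigma^{-1})^*\tilde v$ is closed and coclosed for $g$ on $M\setminus L_\sigma$. By elliptic regularity, $v$ and $\omega$ are smooth away from the branch sets.

\emph{Smoothness of $L_\sigma$.} The section $f^*=\MF(\bx)$ is smooth and vanishes near $L$. By Lemmas \ref{lem:nonlinear} and \ref{lem:linear}, $\MF$ is injective with invertible derivative on the ball $\mathcal B\subset\MX$ of radius $\delta^{3K}$.

Choose finitely many vector fields which span $TL$ at every point, and lift them horizontally to $N$. For $s\in\R^\ell$, let $\psi_s$ be the time-one flow of the corresponding linear combination. The maps $\psi_s$ preserve $r$ and lift to $\MI$. For small $s$, they act on $\MX$ and $C^0_0$ with uniformly bounded norms.

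The map $\MF_s=\psi_s^*\circ\MF\circ(\psi_s^{-1})^*$ is defined by the same formula as $\MF$, with $g$, $u_0$ and $E$ replaced by their pullbacks. These depend smoothly on $s$ in the norms used in Lemma \ref{lem:nonlinear}. So $\MF_s(\bx')$ is jointly smooth in $(s,\bx')$. The implicit function theorem gives a smooth family $\bx_s$ with $\bx_0=\bx$ and $\MF_s(\bx_s)=\psi_s^*f^*$. Since $\|\bx\|\leq2\delta^{8K}$, the element $(\psi_s^{-1})^*\bx_s$ lies in $\mathcal B$ for small $s$. By injectivity it equals $\bx$. Thus $\psi_s^*\sigma$ is smooth in $s$. Evaluating at points of $L$ shows that $\sigma$ is smooth.

\emph{Nondegeneracy.} Along $L$, $D\Phi_\sigma$ induces an isometry of normal bundles. With this identification, the normal coordinate $z'$ of $L_\sigma$ satisfies $z'\circ\Phi_\sigma=z+O(r^{3/2})$. Hence near $L_\sigma$ the form $v$ is bounded and has the primitive
\[
\re\big((B+b)z'^{3/2}\big)+O(r^2).
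\]
As $\|\sigma\|+\|b\|\leq2\delta^{8K}$, the assertions about $v$ follow.

For the last statement, note that the construction of $u_0$ depends continuously on the metric. All the constants above are then uniform along a convergent sequence.
\end{proof}

\section{Existence and transversality}
Given $\ep$, fix $\delta$ as in Proposition \ref{prop:correct}. Let $U_\delta$ be the harmonic section on $T_{2\delta}$ with the same boundary values as $u_0$. By \eqref{hardy}, and after decreasing $\delta$,
\begin{equation}\label{local}
\|U_\delta-u_0\|_{L^2(T_\delta)}\leq C\delta^{m+3}\leq\tfrac14\delta^m .
\end{equation}
It remains to approximate $U_\delta$ on $T_\delta$ by primitives of global harmonic forms. We use unique continuation \cite{Aro}, and the fact that $M\setminus T_\delta$ is connected.

\subsection{Noncompact manifolds}
Choose an exhaustion of $M$ by compact sets $\Omega_0=T_\delta\subset\Omega_1\subset\cdots$, each in the interior of the next, such that no component of $M\setminus\Omega_j$ is relatively compact.

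\begin{lemma}\label{lem:runge}
A section $u$ which is harmonic near $\Omega_j$ is a limit in $L^2(\Omega_j)$ of sections $G\rho$, with $\rho$ smooth and compactly supported in $M\setminus\Omega_{j+1}$.
\end{lemma}
\begin{proof}
Let $\phi\in L^2(\Omega_j)$ be orthogonal to all these sections. By symmetry, $G\phi$ vanishes outside $\Omega_{j+1}$. By unique continuation it vanishes outside $\Omega_j$. Therefore $\int\phi u=-\int\langle\nabla G\phi,\nabla u\rangle=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:open}]
The cohomology of a meridian with coefficients in $\MI$ vanishes, hence so does that of a punctured tube. So $\mathfrak c$ has a smooth closed representative $V_0$ which vanishes on $T$. Put $\rho_0=-\dv V_0$.

We construct sections $w_j$ with $\Delta w_j=\rho_0$ near $\Omega_j$, starting with $w_0=U_\delta$. Given $w_j$, let $\rho'$ be a compactly supported cutoff of $\rho_0$ which agrees with it near $\Omega_{j+1}$. Apply Lemma \ref{lem:runge} to $w_j-G\rho'$. This gives $w_{j+1}=G(\rho'+\rho)$ with
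\[
\|w_{j+1}-w_j\|_{L^2(\Omega_j)}\leq2^{-j-2}\delta^m .
\]
The $w_j$ converge locally to a solution $U$ of $\Delta U=\rho_0$ on $M\setminus L$. By \eqref{local}, $U$ satisfies \eqref{close}. Now apply Proposition \ref{prop:correct} to $V=V_0+dU$.

Conversely, the leading coefficient of a nondegenerate form trivializes $N^{-3/2}$. When $n=3$, this is a complex line bundle over a union of circles, so it is trivial.
\end{proof}

\subsection{Manifolds converging to a space form}
Let $X$ be $\R^n$ or $\HH^n$, and let $L\subset X$ be closed and oriented, of codimension two. Let $\MI$ have holonomy $(-1)^{\mathrm{lk}(\,\cdot\,,L)}$. A Seifert hypersurface gives a push-off of $L$ on which $\MI$ is trivial. Hence $N^{1/2}$ is trivial, and we may choose $B$ without zeros. The bundle $\MI$ is trivial outside a ball containing $T$, and we fix a trivialization there. We give the space of harmonic functions on $X$ the topology of locally uniform convergence.

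\begin{proposition}\label{prop:limit}
Let $(M_j,g_j)$ be connected manifolds with flat Euclidean line bundles $J_j$. Let $\iota_j$ be embeddings into $M_j$ of concentric balls exhausting $X$, such that $\iota_j^*g_j\to g_X$ in $C^\infty_{\rm loc}$. Trivialize $J_j$ over these balls.

Suppose that every $h$ in a dense subspace $\MV$ of the harmonic functions on $X$ is a $C^\infty_{\rm loc}$ limit of functions $h_j$ with $dh_j=\iota_j^*\eta_j$, where $\eta_j$ is a closed and coclosed $J_j$ valued 1-form on $M_j$. Then for every $\ep>0$ and infinitely many $j$, $(M_j,g_j)$ carries a nondegenerate $\ZT$ harmonic 1-form with branch set $\iota_j(L')$, where $L'$ is $\ep$-close to $L$.
\end{proposition}
\begin{proof}
We suppress $\iota_j$. After composing it with diffeomorphisms converging to the identity, we may assume that all the metrics have the same normal coordinates on $T$. So one $\delta$ serves for all large $j$. On $M_j\setminus L$ we use the bundle $\MI\otimes J_j$, with Green operator $G_j$.

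For $f$ supported in a fixed ball, \eqref{hardy} and the Poincar\'e inequality give $\|\nabla G_jf\|_{L^2(M_j)}\leq C\|f\|_{L^2}$. They also bound $G_jf$ in $L^2$ on every fixed ball. After passing to a subsequence, $G_jf\to G'f$ in $L^2_{\rm loc}(X)$ for every compactly supported $f\in L^2$. The operator $G'$ is symmetric, $\Delta G'f=f$, and $G'f$ has finite energy on $X$.

Let $\beta$ be a smooth function which vanishes on a ball containing $T$ and equals $1$ outside a larger ball $\mathcal D$. The operator $D=[\Delta,\beta]$ is skew-adjoint and has compactly supported coefficients. We claim that $U_\delta$ lies in the closure of $\{G'Dh:h\in\MV\}$ in $L^2(T_\delta)$.

Let $\phi\in L^2(T_\delta)$ be orthogonal to this space, and put $w=G'\phi$. Then $\int h\,Dw=0$ for all $h\in\MV$, hence for every harmonic function $h$ on $X$. Expansion in spherical harmonics shows that the Green function of $X$ with pole outside $\overline{\mathcal D}$ is a uniform limit of such $h$ on $\overline{\mathcal D}$. So the Green potential of $Dw=\Delta(\beta w)$ has compact support.

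Subtracting this potential from $\beta w$ leaves a harmonic function of finite energy on $X$. Such a function is constant. This is clear on $\R^n$, and it holds on $\HH^n$ because there are no $L^2$ harmonic 1-forms for $n\geq3$ \cite{Dod}. Thus $dw=0$ near infinity. By unique continuation, $w$ is parallel on $X\setminus T_\delta$. The holonomy then forces $w=0$ there. Hence $\int\phi U_\delta=-\int\langle\nabla w,\nabla U_\delta\rangle=0$, which proves the claim.

Choose $h\in\MV$ with $\|G'Dh+U_\delta\|_{L^2(T_\delta)}\leq\frac14\delta^m$. Put $D_j=[\Delta_{g_j},\beta]$ and
\begin{equation}\label{Vj}
V_j=d(\beta h_j)-dG_j(D_jh_j),
\end{equation}
where $d(\beta h_j)$ is extended by $\eta_j$ outside $\mathcal D$. This form is closed and coclosed on $M_j\setminus L$. On $T$ it has the primitive $-G_j(D_jh_j)$, which converges to $-G'Dh$. By \eqref{local}, condition \eqref{close} holds for large $j$, and Proposition \ref{prop:correct} applies.
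\end{proof}

\subsection{Generic metrics}
Let $M$ be closed, with a flat Euclidean line bundle $J$. Fix $p\in M$ and trivialize $J$ near $p$. Let $\mathcal H_k(g)$ be the space of $k$-jets $\varphi$ at $p$ such that $\varphi(p)=0$ and $\Delta_g\varphi$ has vanishing $(k-2)$-jet.

The Euclidean Laplacian maps homogeneous polynomials of degree $i$ onto those of degree $i-2$. Hence every homogeneous harmonic polynomial of degree $1,\dots,k$ on $T_pM$ is the leading term of an element of $\mathcal H_k(g)$. Also, $d_k=\dim\mathcal H_k(g)$ depends only on $n$ and $k$. Define
\[
e_g:H^1(M;J)\to\mathcal H_k(g)
\]
by taking the jet of the local primitive, vanishing at $p$, of the harmonic representative.

\begin{lemma}\label{lem:jets}
If $\dim H^1(M;J)\geq d_k$, then $e_g$ is onto for an open dense set of metrics.
\end{lemma}
\begin{proof}
Openness is clear. In a given open set of metrics, choose $g$ for which $e_g$ has maximal rank, and suppose that $e_g$ is not onto. Then its kernel contains a nonzero class, with harmonic representative $\eta$. There is also a distribution $\lambda$ of order at most $k$, supported at $p$, which annihilates constants and the image of $e_g$, but not $\mathcal H_k(g)$. Solve $\Delta w=\lambda$ for a distributional section $w$ of $J$. This is possible because $\lambda$ annihilates parallel sections.

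Vary the metric away from $p$, so that $\mathcal H_k$ does not change. Let $\dot a$ be the variation of the tensor density $\sqrt{\det g}\,g^{ij}$, divided by $\sqrt{\det g}$. Since $n\geq3$, $\dot a$ can be any symmetric tensor supported away from $p$. The harmonic representative varies by $d\dot\varphi$, where $\Delta\dot\varphi=-\dv(\dot a\eta)$. As the rank is maximal, the derivative of $e_g$ maps its kernel into its image. Therefore
\[
0=\lambda(\dot\varphi)=\int_M\dot a(\eta,dw).
\]
So the symmetric product of $\eta$ and $dw$ vanishes on $M\setminus\{p\}$. By unique continuation, $\eta\neq0$ on a dense set, and hence $dw=0$ on $M\setminus\{p\}$.

It follows that $\lambda=\Delta\mu$ for a distribution $\mu$ supported at $p$. By ellipticity, $\mu$ has order at most $k-2$. Then $\lambda$ annihilates $\mathcal H_k(g)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
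We show that there is a $k$, depending only on $L$, such that $(M,g)$ carries the required form whenever $e_g$ maps onto $\mathcal H_k(g)$. By Lemma \ref{lem:jets}, we can then take $b(L)=d_k$.

Suppose not, and choose a counterexample $(M_k,g_k,J_k,p_k)$ for each $k$. Fix a basis of the nonconstant homogeneous harmonic polynomials on $\R^n$. Each basis element $P$ of degree $i\leq k$ is, in normal coordinates at $p_k$, the leading term of a local primitive $\varphi$ of a harmonic $J_k$ valued 1-form. Thus $s^{-i}\varphi(sx)\to P(x)$ as $s\to0$.

Replace $g_k$ by $s_k^{-2}g_k$, which does not change its harmonic 1-forms. For $s_k$ small enough, the rescaled metric is within $1/k$ of the Euclidean metric in $C^k$ on the ball of radius $k$. We can arrange the same closeness between each of these finitely many $P$ and its rescaled primitive. Constants are primitives of the zero form. So Proposition \ref{prop:limit} applies, with $\MV$ the space of harmonic polynomials. It produces the required form on infinitely many $M_k$, a contradiction.
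\end{proof}

\section{Euclidean and hyperbolic examples}
\begin{proof}[Proof of Theorem \ref{thm:euclid}]
Apply Proposition \ref{prop:limit} with $M_j=\R^n$, with $\MV$ the harmonic polynomials, and with $h_j=h$. The form \eqref{Vj} is exact, hence so is $v=du$. Near infinity $u=h+G(f-Dh)$. The last term is harmonic there, and lies in $L^{2n/(n-2)}$ by the Sobolev inequality. So it is $O(|x|^{2-n})$.
\end{proof}

Now let $M=\HH^n/\Gamma$ be as in Theorem \ref{thm:hyp}. Passing to a cover, we assume that it is orientable. Let $\MV$ be the space of harmonic functions $h$ on $\HH^n$ such that $dh$ is invariant under a finite index subgroup of $\Gamma$. Its closure $\overline\MV$ contains the constants and is invariant under the commensurator of $\Gamma$.

\begin{lemma}\label{lem:dense}
The space $\MV$ is dense in the harmonic functions on $\HH^n$.
\end{lemma}
\begin{proof}
By separation of variables, the Poisson integrals of spherical harmonics span a dense subspace. So it suffices to show that they lie in $\overline\MV$.

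\emph{The arithmetic case.} The commensurator is dense, so $\overline\MV$ is invariant under all orientation-preserving isometries. It contains a nonconstant function, by the assumption on $b_1$. Using rotations, we see that it contains the Poisson integrals of all spherical harmonics of some degree $k\geq1$. For such a harmonic $Y$, write $x_iY=Y^++Y^-$ with $Y^\pm$ of degree $k\pm1$. The conformal vector field $\nabla x_i$ on the sphere sends $Y$ to $(k+n-2)Y^--kY^+$. So the degrees $k\pm1$ occur as well, and hence all degrees do.

\emph{Dimension three.} We first find a nonconstant $h\in\overline\MV$ with finite energy on a half-space. By Kahn and Markovic \cite{KM}, $\Gamma$ contains a quasi-Fuchsian closed surface group $S$. Take one small round disc in each component of its domain of discontinuity. The pairs of fixed points of elements of $\Gamma$ are dense in $S^2\times S^2$. So some $\gamma_0\in\Gamma$ maps the exterior of the first disc into the second.

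By Klein's combination theorem, $W=\HH^3/\langle S,\gamma_0\rangle$ is obtained from $\HH^3/S$ by deleting a half-space in each end and gluing the two boundary planes. Thus $W$ contains an embedded half-space and a closed two-sided nonseparating surface. The latter is dual to a compactly supported closed 1-form $\eta_0$, with period $1$ on some loop.

Finitely generated subgroups of $\Gamma$ are separable \cite{Agol}. Hence every compact subset of $W$ embeds in an intermediate finite cover of $M$ \cite{Scott}. Apply this to an exhaustion of $W$. On these covers, the harmonic representatives of $\eta_0$ have $L^2$ norm at most $\|\eta_0\|_{L^2}$, and period $1$ on the loop. A subsequence of their pullbacks converges to a nonzero $L^2$ harmonic 1-form on $W$. Its primitive on $\HH^3$ is the required $h$.

Use upper half-space coordinates $(x,y)$ in which $\int y^{-1}|\nabla h|^2\,dx\,dy$ is finite on a box $O\times(0,y_0)$. Then $h(\cdot,y)$ has a limit in $L^2(O)$ as $y\to0$. The limit is a constant $c$, because $\|\nabla_xh(\cdot,y)\|_{L^2(O)}\to0$ along a sequence. Hardy's inequality gives $\int y^{-3}(h-c)^2<\infty$. The function $q=(h-c)/y^2$ satisfies
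\[
q_{yy}+\frac3yq_y+\Delta_xq=0,\qquad\int|\nabla q|^2y^3\,dx\,dy<\infty .
\]
So $q$ extends to a harmonic function on an open subset of $\R^2\times\R^4$, with $y$ the radius in $\R^4$. It is real analytic, and the equation determines it from $q(x,0)$. Since $h$ is not constant, $q(x,0)\neq0$ on a nonempty open set.

Let $\gamma\in\Gamma$ have its attracting fixed point $\xi_+$ in this set, and let $\xi_-$ be its repelling fixed point. Let $\mathsf P(\cdot,\xi)$ be the Poisson kernel normalized at a point $o$, so that $\mathsf P(\cdot,\infty)=y^2/y(o)^2$. Then, locally uniformly,
\[
\frac{h\circ\gamma^j-c}{y(\gamma^jo)^2}=(q\circ\gamma^j)\,\mathsf P(\cdot,\gamma^{-j}\infty)\longrightarrow q(\xi_+,0)\,\mathsf P(\cdot,\xi_-).
\]
The possible points $\xi_-$ are dense in $S^2$. So $\overline\MV$ contains every Poisson kernel, and hence the Poisson integral of every continuous function.
\end{proof}

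\begin{proof}[Proof of Theorem \ref{thm:hyp}]
Let $\Gamma_j$ be the intersection of all subgroups of $\Gamma$ of index at most $j$. Since $\Gamma$ is finitely generated and residually finite, $\Gamma_j$ has finite index, and each ball of $\HH^n$ embeds in $M_j=\HH^n/\Gamma_j$ for large $j$. For every $h\in\MV$, the form $dh$ descends to $M_j$ for large $j$. By Lemma \ref{lem:dense}, Proposition \ref{prop:limit} applies with $J_j$ trivial, and this proves the theorem.
\end{proof}

\end{document}
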